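\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
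\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stokes data of quantum differential equations via quasi-BPS categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35, 14F08. Secondary 16G20, 34M40}
\keywords{Gamma conjecture, Stokes structures, quasi-BPS categories, quivers with potentials, shifted Yangians}

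\begin{document}

\begin{abstract}
Given a symmetric quiver, we solve the quantum differential equation of its noncommutative Hilbert schemes at the irregular singular point. We compute the exponents, and we show that the Stokes decomposition is induced, through the Gamma class, by a semiorthogonal decomposition of the derived category into products of quasi-BPS categories. This proves the Gamma conjecture II, in its equivariant and non-semisimple form, for all these varieties.

The result passes to quivers with potentials whenever the specialization map is injective. There the equation is the Casimir equation of an antidominantly shifted Yangian found by Cao, Okounkov, Zhou and Zhou. In particular, we obtain the exponents and the Stokes decomposition for Hilbert schemes of points on $\mathbb C^3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength{\parskip}{1ex}

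\section{Introduction}

\subsection{Overview}

For a symmetric quiver with potential and antidominant framing, Cao, Okounkov, Zhou and Zhou \cite[Thms.~1.5, 1.6]{COZZ2} expressed quantum multiplication by divisors through Casimir elements of a shifted Yangian. Their leading example is $\Hilb^n(\C^3)$. A nonzero shift changes the nature of the resulting \textit{quantum differential equation}: some of its terms become polynomial in the K\"ahler variables, and it acquires an \textit{irregular} singular point. To solve the equation, one has to find the exponents and the Stokes data at this point, and to connect them with the solutions normalized at the large volume limit. For $\Hilb^n(\C^2)$, whose equation is Fuchsian, the connection problem was solved in \cite{OP}.

For a Fano manifold, the expected answer is Dubrovin's conjecture \cite{Dub}. It was refined to the \textit{Gamma conjecture II} by Galkin, Golyshev and Iritani \cite{GGI}, and extended beyond semisimple quantum cohomology by Sanda and Shamoto \cite{SS}. It predicts that the Stokes decomposition of the space of solutions comes from a semiorthogonal decomposition of the derived category.

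We prove this for the moduli spaces of cyclic framed representations of an arbitrary symmetric quiver. Their quantum cohomology is in general not semisimple. The pieces attached to the multiple eigenvalues turn out to be the \textit{quasi-BPS categories} of \cite{SVdB1,PT1,PT2}, which arose in noncommutative geometry and in categorical Donaldson--Thomas theory with no reference to curve counting.

\subsection{The quantum differential equation}\label{sect on qde}

Let $Q$ be a symmetric quiver with adjacency matrix $\sQ$, and put $\sC=\sQ-\mathrm{id}$. Denote by $\fM_\alpha=[R(\alpha)/G_\alpha]$ the stack of its representations of dimension $\alpha$. Given $\bv,\bd\in\bN^{Q_0}$, the \textit{noncommutative Hilbert scheme} $X$ parametrizes representations $V$ of dimension $\bv$, together with $\bd_i$ vectors in each $V_i$ that generate $V$. In the notation of \cite{COZZ2}, the framing is $(\bd,0)$ and the shift is $-\bd$. We assume $X\neq\emptyset$. It is smooth, and projective over an affine variety $X_0$.

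Let $\sT$ be the torus that scales all arrows, framing arrows included, independently. Its fixed locus in $X$ is proper. We specialize the equivariant parameters to a point $a=(a_e)$ in a small neighbourhood of $0\in\Lie\sT$, and write $H_a$ for the corresponding fibre of $H_\sT^*(X)$. The value $a=0$ is allowed. With $D_i=c_1(V_i)$ and $z_i=e^{t_i}$, the quantum connection is
$$\nabla=d+\sum_{i\in Q_0}(D_i\star)\,dt_i .$$
Following Iritani \cite{Iri1}, we attach to $E\in K_\sT(X)$ the flat section
$$\Psi(E)=\big(1+O(z)\big)\,e^{-t\cdot D}\,\widehat\Gamma_X\,\Ch(E).$$
Here $\widehat\Gamma_X=\prod\Gamma(1+w)$ is a product over the Chern roots of $TX$, and $\Ch=(2\pi i)^{\deg/2}\operatorname{ch}$.

For $0<\alpha\leqslant\bv$, put $\eta_\alpha=\alpha\cdot\sC(\bv-\alpha)$. The connection is rational, with poles only along $z^\alpha=(-1)^{\eta_\alpha}$ for $\bd\cdot\alpha=0$ (Proposition \ref{prop connection}). We fix $\delta\in\bR^{Q_0}$ such that $q=e^{2\pi i\delta}$ avoids these divisors:
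\begin{equation}\label{equ on delta}
q^\alpha\neq(-1)^{\eta_\alpha}\quad\text{whenever }\ 0<\alpha\leqslant\bv,\ \ \bd\cdot\alpha=0 .
\end{equation}
This is no condition if all $\bd_i>0$. We continue $\Psi(E)$ through the convex region $\{\Re t_i<0\text{ if }\bd_i=0\}$ and restrict it to the line $t=\bd\log\zeta+2\pi i\delta$. There it solves
\begin{equation}\label{equ qde}
\zeta\frac{d\Psi}{d\zeta}+c_1\star\Psi=0,\qquad c_1=\sum_i\bd_iD_i .
\end{equation}
The irregular singular point is $\zeta=\infty$.

\subsection{Exponents}

A \textit{configuration} is a finite set $\pi=\{(\alpha_k,\xi_k)\}$ of nonzero dimension vectors $\alpha_k$ and distinct points $\xi_k$ of the unit circle, such that
$$\sum_k\alpha_k=\bv,\qquad \xi_k^{\,\bd\cdot\alpha_k}=(-1)^{\eta_{\alpha_k}}q^{\alpha_k}.$$
Each pair $(\alpha,\xi)$ determines a quasi-BPS category $\bS(\alpha,\xi)\subset D^b(\fM_\alpha)$. It is generated by the vector bundles whose highest weights lie in an explicit polytope (Definition \ref{def window}). Let $b(\alpha,\xi)$ be the number of these bundles, and put
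$$u_\pi=\sum_k(\bd\cdot\alpha_k)\,\xi_k-u_0,\qquad b_\pi=\prod_kb(\alpha_k,\xi_k).$$
The constant $u_0$ comes from a scalar mirror map and does not depend on $\pi$, see \eqref{equ on u0}.

\begin{Theorem}(Theorem \ref{thm filtration})\label{intro thm exponents}
The eigenvalues of the non-equivariant operator $c_1\star$ at $z=q$ are the numbers $u_\pi$, where $\pi$ is counted $b_\pi$ times. Equation \eqref{equ qde} is of exponential type: at $\zeta=\infty$ it is formally a direct sum of regular singular equations twisted by the functions $e^{-u_\pi\zeta}$.
\end{Theorem}

We call these eigenvalues the \textit{exponents}.

\subsection{The Gamma conjecture II}

A rotation of $\zeta$ can be absorbed in $\delta$. So we may assume that distinct exponents have distinct real parts. The space of solutions of \eqref{equ qde} then has a \textit{Stokes decomposition} $\bigoplus_u\mathsf V_u$. The summand $\mathsf V_u$ consists of those $\Psi$ for which $e^{u\zeta}\Psi$ grows at most polynomially in the sector $0\leqslant\arg\zeta\leqslant\pi$. Our main result is the following.

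\begin{Theorem}(Theorems \ref{thm sod}, \ref{thm gamma})\label{intro thm gamma}
There is a semiorthogonal decomposition $D^b(X)=\langle\cD_u\rangle$, indexed by the exponents in the order of decreasing real part, with the following properties.
\begin{itemize}
\item The solutions $\Psi(E)$, for $\sT$-equivariant objects $E$ of $\cD_u$, span $\mathsf V_u$.
\item The category $\cD_u$ has a semiorthogonal decomposition into the categories $\boxtimes_k\,\bS(\alpha_k,\xi_k)$, one for each configuration with $u_\pi=u$.
\item The decomposition is obtained by mutations from the one given by the Hall products $\bS(\alpha_1,\xi_1)*\cdots*\bS(\alpha_l,\xi_l)$, with factors ordered by decreasing $\Re\xi_k$.
\end{itemize}
\end{Theorem}

In particular, the Stokes matrices are computed by the Euler form (Remark \ref{rmk on stokes matrix}).

\subsection{Potentials and Hilbert schemes of points on $\C^3$}

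For a potential $\sw$, the specialization map of \cite{COZZ1} sends critical cohomology onto a subconnection of \eqref{equ qde}. Theorem \ref{intro thm gamma} restricts to it (Proposition \ref{prop potential}). When the map is injective, which is the hypothesis of the Casimir formula in \cite{COZZ2}, this subconnection is the quantum connection on critical cohomology. Injectivity holds, for instance, for all generalized conifolds \cite{Cao}. The basic example takes the following form.

\begin{Theorem}(Theorem \ref{thm hilb})\label{intro thm hilb}
Let $n\geqslant2$ and $q=1$. The exponents of the quantum differential equation of $\Hilb^n(\C^3)$ are the sums $\sum_jk_j\xi_j$, one for each multiset of pairs $(k_j,\xi_j)$ with $\sum_jk_j=n$ and $\xi_j^{k_j}=1$. The Stokes summand with exponent $u$ is spanned by the solutions $\Psi(E)$, where $E$ runs over the equivariant objects of $\cD_u$ supported on $\{\sw=0\}$.
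\end{Theorem}

Thus the spectrum of quantum multiplication refines MacMahon's formula for the number of plane partitions.

\subsection{Method and earlier work}

The Gamma conjecture II and its variants are known for projective spaces and Grassmannians \cite{GGI}, toric varieties \cite{Iri2}, Fano complete intersections \cite{SS} and del Pezzo surfaces \cite{HKLS}, among other cases. An equivariant version for projective spaces is in \cite{TV}.

We write $\Psi(E)$ as a Mellin--Barnes integral, the hemisphere partition function of \cite{HoR}. For tori, such integrals were compared with derived equivalences in \cite{BH,SVdB2}. The passage to the maximal torus follows \cite{Mar,BCK}. The idea of removing quantum corrections by a degree bound on descendants is from \cite{AO}, and the polynomials we use for it are those of zonotopal algebra \cite{HR}. Decompositions into quasi-BPS categories, with factors ordered by slope, are due to \v Spenko--Van den Bergh and P\u adurariu--Toda \cite{SVdB1,PT1,PT2}, see also \cite{BPT}. The arguments of \S\ref{sect on sod} adapt theirs.

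The new step is the asymptotic analysis. For $\zeta\to\infty$, the integration variables form clusters near the points $\zeta\xi_k$, and the integrand has infinitely many poles between any two clusters. A Hall product cancels the poles on one side. The contours of the clusters can then be separated, provided they are nested in the order of the factors. The contours that give sharp bounds are nested according to the \textit{absolute value} of the slope. We show that this unusual order still yields a semiorthogonal decomposition. The inequalities that define a quasi-BPS category are then exactly those needed to bound the integral inside a cluster.

We do not treat out-going framing arrows. We also make no claim about the kernel of the specialization map, which can be nonzero \cite{Cao}.

\section{Hall products and semiorthogonal decompositions}\label{sect on sod}

In this section, we decompose $D^b(X)$ into Hall products of quasi-BPS categories, in the order required by \S\ref{sect on growth}.

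\subsection{Windows}

For $\alpha\leqslant\bv$, let $I_\alpha=\{(i,k)\mid i\in Q_0,\,1\leqslant k\leqslant\alpha_i\}$. This set labels the standard basis $(\varepsilon_p)$ of the weight lattice of $G_\alpha$. We regard vectors in $\bR^{Q_0}$ as Weyl invariant vectors in $\bR^{I_\alpha}$. If $p,p'\in I_\alpha$ lie over $i,j\in Q_0$, put $c_{pp'}=\sQ_{ij}$ and $d_p=\bd_i$. We think of distinct $p,p'$ as joined by $c_{pp'}$ edges. For $S\subset I_\alpha$ and $y\in\bR^{I_\alpha}$, put
$$y_S=\sum_{p\in S}y_p,\qquad |y|=y_{I_\alpha},\qquad n_S=\sum_{p\in S,\ p'\notin S}c_{pp'}.$$
Let $\rho_\alpha$ be half the sum of the positive roots, and define
$$\kappa_\alpha=-\delta+\tfrac12\sC(\bv-\alpha),\qquad\Lambda_\alpha=\rho_\alpha+\kappa_\alpha+\bZ^{I_\alpha}.$$
We call $\nu\in\Lambda_\alpha$ \textit{dominant} if it is strictly decreasing over each vertex. In this case $V_\nu$ denotes the vector bundle on $\fM_\alpha$ with highest weight $\nu-\rho_\alpha-\kappa_\alpha$.

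A real number $s$ is a \textit{slope} if $s\,\bd\cdot\alpha\in-\delta\cdot\alpha+\frac12\eta_\alpha+\bZ$ for some $0<\alpha\leqslant\bv$. By \eqref{equ on delta}, such an $\alpha$ has $\bd\cdot\alpha>0$. So slopes form a discrete $1$-periodic set.

Let $\nu\in\Lambda_\alpha$, and let $B\subset I_\alpha$ be nonempty, of dimension vector $\beta$. For any choice of signs, the vector $(\nu_p+\frac12\sum_{p'\notin B}\pm c_{pp'})_{p\in B}$ lies in $\Lambda_\beta$. Summing its coordinates, we see that
\begin{equation}\label{equ regular}
\nu_B+\frac12\sum_{p\in B,\ p'\notin B}\pm c_{pp'}=s\,d_B\quad\Longrightarrow\quad s\text{ is a slope and }d_B>0 .
\end{equation}

\begin{Definition}\label{def window}
We say that $\nu\in\Lambda_\alpha$ \textit{lies in} $[s_-,s_+]$ if
$$s_-d_S-\tfrac12n_S\leqslant\nu_S\leqslant s_+d_S+\tfrac12n_S\quad\text{for all }S\subset I_\alpha .$$
Let $\bH_{[s_-,s_+]}(\alpha)\subset D^b(\fM_\alpha)$ be the thick subcategory generated by the $V_\nu$ with $\nu$ dominant and lying in $[s_-,s_+]$. A subscript $m$ indicates the part with $|\nu|=m$. The \textit{quasi-BPS category} of slope $s$ is $\bS(\alpha)_s=\bH_{[s,s]}(\alpha)$.
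\end{Definition}

Tensoring with $\bigotimes_i(\det V_i)^{\bd_i}$ identifies $\bS(\alpha)_s$ with $\bS(\alpha)_{s+1}$, and we write $\bS(\alpha,e^{-2\pi is})$ for either. By \eqref{equ regular}, the category $\bH_{[s_-,s_+]}(\alpha)$ depends only on the set of slopes in the interval. For $\alpha\neq0$, it is zero if this set is empty.

\subsection{Hall products}

Let $\alpha=\alpha'+\alpha''$. Let $R^+\subset R(\alpha)$ and $P\subset G_\alpha$ be the stabilizers of a graded subspace $V'$ of dimension $\alpha'$, with quotient $V''$. Consider
$$\fM_{\alpha'}\times\fM_{\alpha''}\xleftarrow{\ \mathsf q\ }[R^+/P]\xrightarrow{\ \mathsf p\ }\fM_\alpha,\qquad E'*E''=\mathsf p_*\mathsf q^*\big(E'\boxtimes(E''\otimes L)\big),$$
where $L=\bigotimes_j(\det V_j'')^{(\sC\alpha')_j}$.

We identify $I_{\alpha''}$ with the subset $S\subset I_\alpha$ formed by the first $\alpha_i''$ elements over each vertex, and $I_{\alpha'}$ with its complement. We apply the Koszul resolution of $R^+$ and the Borel--Weil--Bott theorem. They show that $V_{\nu'}*V_{\nu''}$ is an iterated extension of shifted bundles, labelled by the weights
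\begin{equation}\label{equ koszul}
\widetilde\nu=(\nu'',\nu')+\frac12\sum\pm(\varepsilon_p-\varepsilon_{p'}).
\end{equation}
The sum has one term, with its own sign, for each edge between $p\in S$ and $p'\notin S$. A weight $\widetilde\nu$ contributes $V_{\sigma\widetilde\nu}$ if some permutation $\sigma$ in the Weyl group makes it dominant, and zero otherwise. The zeroth term of the Koszul complex has all signs $+$.

Let $x_p$ be the Chern roots of the tautological bundles. Define the \textit{symbol} of a $\sT$-equivariant object on $\fM_\alpha$ by
$$[E]=\Ch(E)\sum_\sigma\sgn(\sigma)\,e^{2\pi i(\sigma\rho_\alpha+\kappa_\alpha)\cdot x}.$$
Consider dominant weights $\nu^k\in\Lambda_{\alpha_k}$, placed on the blocks of a partition $I_\alpha=S_1\sqcup\dots\sqcup S_l$. The Koszul resolution shows that, up to a nowhere vanishing function of $a$, the symbol of $V_{\nu^1}*\cdots*V_{\nu^l}$ is the antisymmetrization of
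\begin{equation}\label{equ symbol}
\prod_ke^{2\pi i\nu^k\cdot x}\ \prod_{k<m}\ \prod_{p\in S_k,\ p'\in S_m}\ \prod_{e\colon p\to p'}\sin\pi(x_{p'}-x_p+a_e).
\end{equation}
Here $e$ runs over the arrows of $Q$ between the underlying vertices.

\subsection{Splitting an interval}

The point of the next result is that the factors can be taken in either order.

\begin{Proposition}\label{prop two blocks}
Let $s_-\leqslant c\leqslant s_+$, where $c$ is not a slope. Consider the Hall products on the two families of categories
$$(+)\quad\bH_{[s_-,c]}(\alpha')_{m'}\boxtimes\bH_{[c,s_+]}(\alpha'')_{m''},\qquad\qquad(-)\quad\bH_{[c,s_+]}(\alpha')_{m'}\boxtimes\bH_{[s_-,c]}(\alpha'')_{m''},$$
each indexed by $m',m''$ and the decompositions $\alpha=\alpha'+\alpha''$. In each family the functors are fully faithful, and their images form a semiorthogonal decomposition of $\bH_{[s_-,s_+]}(\alpha)$. In $K$-theory, the products of generators are related to the generators of $\bH_{[s_-,s_+]}(\alpha)$ by a triangular matrix with $\pm1$ on the diagonal.
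\end{Proposition}

\begin{proof}
Steps 1--3 treat the family $(+)$. For any weight $\nu$, put
$$g_\nu(S)=\nu_S-c\,d_S-\tfrac12n_S,\qquad N(\nu)=\max_Sg_\nu(S).$$

\textbf{Step 1.} The maximum is attained at a unique $S$. Indeed, $n_S$ is submodular, so maximizers are closed under union and intersection. An equality $g_\nu(S)=g_\nu(S')$ with $S\subsetneq S'$ would contradict \eqref{equ regular} for $B=S'\setminus S$.

The numbers $d_S$ and $n_S$ are Weyl invariant. So uniqueness gives $\nu_p>\nu_{p'}$ whenever $p\in S$ and $p'\notin S$ lie over the same vertex.

\textbf{Step 2.} Let $\nu$ be dominant and lie in $[s_-,s_+]$, with maximizer $S$. By Step 1, $S$ consists of initial elements over each vertex. Define $\nu',\nu''$ by writing $\nu$ in the form \eqref{equ koszul} with all signs $+$. They are dominant.

The inequalities $g_\nu(S\cup B)\leqslant g_\nu(S)$ are the upper bounds for $\nu'$ at $c$. The inequalities $g_\nu(S\setminus B)\leqslant g_\nu(S)$ are the lower bounds for $\nu''$ at $c$. The bounds for $\nu$, applied to subsets of one block, are the lower bounds for $\nu'$ at $s_-$ and the upper bounds for $\nu''$ at $s_+$. Hence $\nu'$ lies in $[s_-,c]$ and $\nu''$ lies in $[c,s_+]$.

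Conversely, start with such $\nu',\nu''$, and let $\widetilde\nu$ be any weight \eqref{equ koszul}. For $B\subset I_\alpha$, put $B''=B\cap S$ and $B'=B\setminus S$. Counting the edges between the blocks that are cut by $B$ gives
$$\big|\widetilde\nu_B-\nu'_{B'}-\nu''_{B''}\big|\leqslant\tfrac12\big(n_B-n'_{B'}-n''_{B''}\big),$$
where $n',n''$ are computed inside the blocks. It follows that $\widetilde\nu$ lies in $[s_-,s_+]$, and that
$$g_{\widetilde\nu}(B)\leqslant g_{\nu'}(B')+g_{\nu''}(B'')\leqslant|\nu''|-c\,\bd\cdot\alpha''.$$
The maximizers of $g_{\nu'}$ and $g_{\nu''}$ are $\emptyset$ and $S$. So equality holds throughout if and only if $B=S$ and all signs are $+$.

Let $\nu$ be the weight with all signs $+$. Its maximizer is $S$, so it is dominant by Step 1. Thus $\nu\leftrightarrow(\nu',\nu'')$ is a bijection. Moreover, the zeroth Koszul term gives a map
\begin{equation}\label{equ top term}
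V_\nu\longrightarrow V_{\nu'}*V_{\nu''},
\end{equation}
whose cone is generated by bundles $V_\mu$ with $\mu$ in $[s_-,s_+]$, $|\mu|=|\nu|$ and $N(\mu)<N(\nu)$. This proves triangularity. By induction on $N$, it also proves that the Hall products generate.

\textbf{Step 3.} Call $(\alpha'',|\nu'|,|\nu''|)$ the \textit{type} of $\nu$. It determines $N(\nu)$. Let $\mu$ be dominant with $N(\mu)\leqslant N(\nu)$, and let $F=V_{\nu'}\boxtimes(V_{\nu''}\otimes L)$. Let $\mathfrak n$ be the nilradical of $\Lie P$. Regarding $V_\mu$ and $F$ as representations, adjunction gives
$$\RHom(V_\mu,V_{\nu'}*V_{\nu''})=R\Gamma\big(\mathfrak n,\,V_\mu^*\otimes\cO(R^+)\otimes F\big)^{G_{\alpha'}\times G_{\alpha''}}.$$
This vanishes unless $|\mu|=|\nu|$.

Now use the cocharacter that scales $V''$. It has nonnegative weights on $\bigwedge^\bullet\mathfrak n^*\otimes\cO(R^+)$, with weight zero part $\cO(R(\alpha')\times R(\alpha''))$. Its smallest weight on $V_\mu^*\otimes F$ is
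$$\nu_S-\mu_S=g_\nu(S)-g_\mu(S)\geqslant N(\nu)-N(\mu)\geqslant0 .$$
So the complex vanishes unless $S$ is the maximizer of $\mu$ and $\mu$ has the type of $\nu$. In that case only the top weight space of $V_\mu$ contributes, and the complex equals $\RHom(V_{\mu'}\boxtimes V_{\mu''},V_{\nu'}\boxtimes V_{\nu''})$.

By what we have just shown, the cone of \eqref{equ top term} for $\mu$ has no morphisms to any shift of $V_{\nu'}*V_{\nu''}$. So we may replace $V_\mu$ by $V_{\mu'}*V_{\mu''}$ in the computation. This proves semiorthogonality, with types ordered by decreasing $N$. It also proves full faithfulness, since \eqref{equ top term} is adjoint to the projection onto the top weight space.

\textbf{Step 4.} The anti-equivalence $E\mapsto E^\vee\otimes\bigotimes_i(\det V_i)^{-(\sC(\bv-\alpha))_i}$ of $D^b(\fM_\alpha)$ changes the signs of $\delta$ and $\nu$. The relative dualizing complex of $\mathsf p$ is a shift of the character with exponents $-\sC\alpha''$ on $\det V'$ and $\sC\alpha'$ on $\det V''$. So, by Grothendieck duality, the anti-equivalence commutes with $*$ up to a shift. It takes the family $(+)$ for $-\delta$ and $[-s_+,-s_-]$ to the family $(-)$.
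\end{proof}

\subsection{The decomposition of $D^b(X)$}

Assume that $\frac12$ is not a slope. Given a configuration $\pi$, write $\xi_k=e^{-2\pi is_k}$ with $|s_k|<\frac12$. We order the pairs so that $|s_1|\leqslant\dots\leqslant|s_l|$, with the negative slope first in case of a tie. The \textit{basic objects} of $\pi$ are the pullbacks to $X$ of the $b_\pi$ products
$$V_{\nu^1}*\cdots*V_{\nu^l},\qquad \nu^k\in\Lambda_{\alpha_k}\text{ dominant and lying in }[s_k,s_k].$$
They are $\sT$-equivariant. Let $\cA_\pi\subset D^b(X)$ be the thick subcategory they generate.

\begin{Theorem}\label{thm sod}
The Hall product gives an equivalence $\boxtimes_k\,\bS(\alpha_k,\xi_k)\cong\cA_\pi$. The categories $\cA_\pi$ are admissible and, in a suitable order, form a semiorthogonal decomposition of $D^b(X)$. The basic objects form a basis of $K(X)$.
\end{Theorem}

\begin{proof}
Remove the slopes from $[-\frac12,\frac12]$ one at a time, in the order of decreasing absolute value. Each is the largest or the smallest of the remaining slopes, so Proposition \ref{prop two blocks} splits it off as the last factor. This decomposes each $\bH_{[-1/2,1/2]}(\bv)_m$ into the required products.

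Let $Y$ be the quiver variety obtained by adding $\bd$ out-going framing arrows. It is the total space of a vector bundle over $X$, and it is a GIT quotient of a self-dual representation. The bundles $V_\nu$ with $\nu$ in $[-\frac12,\frac12]$ are those of a magic window for $Y$. Its boundary contains no lattice point, because $\frac12$ is not a slope. By \cite[Thm.~3.2, Prop.~4.4]{HLS}, these bundles generate $D^b(Y)$, form a basis of $K(Y)$, and have the same $\RHom$ on $Y$ as on the ambient stack.

Hence they generate $D^b(X)$ and form a basis of $K(X)$. Taking degree zero parts for the scaling of the fibres of $Y$, we obtain
$$\RHom_X(V_\mu,V_\nu)=\bigoplus_{k\geqslant0}\RHom_{\fM_\bv}\Big(V_\mu,\,V_\nu\otimes\operatorname{Sym}^k\bigoplus_i(V_i^*)^{\oplus\bd_i}\Big).$$
Only $k=|\nu|-|\mu|$ contributes. So each $\bH_{[-1/2,1/2]}(\bv)_m$ embeds in $D^b(X)$, and these subcategories are semiorthogonal.

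It remains to prove admissibility. The category $D^b(X)$ is strongly generated and Ext-finite over $\cO(X_0)$. The same therefore holds for each component. On an idempotent complete category with these two properties, every finite cohomological functor is representable \cite[Cor.~4.18]{Rou}. Applying this to $\cA_\pi$ and to its opposite gives both adjoints of the inclusion.
\end{proof}

\begin{Remark}\label{rmk on equivariant}
The variety $X$ has a $\sT$-invariant affine paving \cite{ER}. So $K_\sT(X)$ is free over $K_\sT(\mathrm{pt})$, and for small $a$ the map $\Ch$ identifies its fibre at $e^{2\pi ia}$ with $H_a$. A semiorthogonal decomposition preserved by $\sT$ lifts to the equivariant category \cite{Ela}. It follows that the basic objects give a basis of $H_a$, and that those of $\pi$ span the image of $K_\sT(\cA_\pi)$.
\end{Remark}

\section{The quantum connection}\label{sect on connection}

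In this section, we express the flat sections of $\nabla$ through explicit hypergeometric series.

\subsection{Abelianization}

Put $I=I_\bv$ and $\rho=\rho_\bv$. Let $W$ be the Weyl group of $G_\bv$ and $\Delta(x)$ the product of the positive roots. The weights $w$ of the space of framed representations are
$$x_{p'}-x_p+a_e\quad\text{for arrows }e\colon p\to p',\qquad\qquad x_p+a_e\quad\text{for framing arrows }e\text{ into }p.$$
We write $\bar w$ for $w$ at $a=0$. For nonempty $S\subset I$, with indicator vector $1_S$, put
$$e_S^\pm=\prod_{\bar w(1_S)=\pm1}w,\qquad\cJ=(e_S^+)_{S}\subset\C[x,a].$$
The GIT quotient $X^\ab$ by the maximal torus is a smooth toric variety. On it, the arrows entering $S$ cannot all vanish. So $\cJ$ maps to zero in $H^*_\sT(X^\ab)$.

The map $\C[x,a]^W\to H_\sT^*(X)$ is surjective, and the localized pairing $(f,f')=\int_Xff'$ is nondegenerate. Martin's formula \cite{Mar}, applied to integrals defined by localization as in \cite{HP}, reads
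\begin{equation}\label{equ martin}
\int_Xf=\frac{\pm1}{|W|}\int_{X^\ab}\Delta^2f .
\end{equation}
In particular, a symmetric polynomial $f$ vanishes on $X$ if $\Delta f\in\cJ$.

\subsection{A reduction lemma}

Let $\cG$ be the graph on $I\sqcup\{\infty\}$ with $c_{pp'}$ edges between distinct $p,p'$, and $d_p$ edges between $p$ and $\infty$. It is connected, since $X\neq\emptyset$. Put $x_\infty=0$ and orient the edges arbitrarily. An edge $\ell$ gives a linear form $x_\ell=x_p-x_{p'}$, and a set $Y$ of edges gives $x_Y=\prod_{\ell\in Y}x_\ell$. Define
\begin{gather*}
\cP=\operatorname{Span}_{\C[a]}\{x_Y\mid\cG\setminus Y\text{ is connected}\},\\
\cR=\C[a]\,[z_p]_{p\in I}\,\big[(1-(-1)^{n_S}z^S)^{-1}\big]_{S\neq\emptyset,\ d_S=0},
\end{gather*}
where $z^S=\prod_{p\in S}z_p$. The module $\cP$ is graded and $W$-stable.

\begin{Lemma}\label{lem reduction}
There are operators $M_p(z)\in\operatorname{End}_{\C[a]}(\cP)\otimes_{\C[a]}\cR$, homogeneous of degree one at $z=0$, with the following property. Let $F$ be a $\C[a]$-linear map from $\C[x,a]$ to an $\cR$-module, such that
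\begin{equation}\label{equ relation}
F(h\,e_S^+)=z^SF(h\,e_S^-)\quad\text{for all }S\text{ and all }h\text{ invariant under translation by }1_S .
\end{equation}
Then $F(x_pg)=F(M_p(z)g)$ for all $g\in\cP$. Moreover, $\cP+\cJ=\C[x,a]$.
\end{Lemma}

\begin{proof}
Choose a basis of $\cP$ among the $x_Y$. Since $\cG\setminus Y$ is connected, $x_p$ is a linear combination of the $x_\ell$ with $\ell\notin Y$. So it suffices to treat $x_\ell x_Y$.

If this product is not one of the spanning elements of $\cP$, then $\cG\setminus(Y\cup\ell)$ has two components. Let $S$ be the one that does not contain $\infty$, and let $C\subset Y\cup\ell$ be the set of edges leaving $S$. Then $x_\ell x_Y=hx_C$, where $h=x_{Y\setminus C}$ is invariant under translation by $1_S$. Also $hx_{C'}\in\cP$ for every proper subset $C'\subset C$. Therefore $hx_C\equiv\pm he_S^+$ modulo $\cP$.

If $d_S>0$, then $he_S^-\in\cP$, and we apply \eqref{equ relation} directly. If $d_S=0$, then $h(e_S^--(-1)^{n_S}e_S^+)\in\cP$, and \eqref{equ relation} gives
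$$F(he_S^+)=\frac{z^S}{1-(-1)^{n_S}z^S}\,F\big(h(e_S^--(-1)^{n_S}e_S^+)\big).$$
This defines $M_p$. The same argument shows that $\cP+\cJ$ is an ideal, and it contains $1$.
\end{proof}

Let $\cC$ be the space of symmetric polynomials $f$ with $\Delta f\in\cP$. Antisymmetrizing the last statement of the lemma, we see that $\cC\to H^*_\sT(X)$ is surjective. In degree zero this gives $1\in\cC$.

\subsection{Descendant $I$-functions}

For $g\in\C[x,a]$, define
$$I_g^\ab(z,\epsilon)=\sum_{\lambda\in\bN^I}z^\lambda\,g(x+\epsilon\lambda)\,A_\lambda,\qquad A_\lambda=\prod_w\frac{\prod_{k\leqslant0}(w+k\epsilon)}{\prod_{k\leqslant\bar w(\lambda)}(w+k\epsilon)}.$$
If $\lambda\in\bZ^I$ has a negative entry, then $A_\lambda$ is divisible by $e_S^+$ for $S=\{p\mid\lambda_p<0\}$. So, modulo $\cJ$, we may sum over $\bZ^I$. Shifting $\lambda$ by $1_S$ then shows that $g\mapsto I_g^\ab$ satisfies \eqref{equ relation} modulo $\cJ$.

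Let $\lambda\neq0$. Each edge with $x_\ell(\lambda)\neq0$ contributes at most $-1$ to the $\epsilon$-degree of $A_\lambda$. A spanning element $x_Y$ of $\cP$ omits at least one such edge. Hence, expanding at $\epsilon=\infty$,
\begin{equation}\label{equ degree bound}
I_g^\ab=g+O(\epsilon^{-1})\quad\text{for }g\in\cP .
\end{equation}

Now consider quasimaps $\mathbb P^1\to X$ with no base point at $\infty$ \cite{CKM}. Let $\epsilon$ be the weight of the rotation at $0$. Insert a symmetric polynomial $f$ at $0$, and push forward by $\ev_\infty$ using localization. This defines a series $I_f$ with coefficients in $H_\sT^*(X)(\!(\epsilon^{-1})\!)$. The fixed loci are labelled by the splitting types $\lambda\in\bN^I/W$, and on them $f$ restricts to $f(x+\epsilon\lambda)$. Their contributions are computed in \cite{BCK,Web}, and give
\begin{equation}\label{equ abelianization}
I_f=\Delta^{-1}\,I^\ab_{\Delta f}\,\Big|_{z_p=(-1)^{\bv_i-1}z_i\ \text{for }p\text{ over }i}\ .
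\end{equation}

\begin{Proposition}\label{prop connection}
We have $I_1=1+\tau\epsilon^{-1}+O(\epsilon^{-2})$, where $\tau$ is a scalar series. The operators $D_i\star$ and the functions $\partial\tau/\partial t_i$ are rational in $z$, with poles only along $z^\alpha=(-1)^{\eta_\alpha}$ for $0<\alpha\leqslant\bv$, $\bd\cdot\alpha=0$. For $f\in\cC$,
\begin{equation}\label{equ pairing with I}
(f,\Psi(E))=e^\tau\int_Xe^{-t\cdot D}\,I_f\big|_{\epsilon=-1}\,\widehat\Gamma_X\Ch(E).
\end{equation}
\end{Proposition}

\begin{proof}
\textbf{Step 1.} The expansion of $I_1$ follows from \eqref{equ degree bound}. The series $\tau$ is homogeneous of degree one, where $\deg z^\beta=\bd\cdot\beta$. So it suffices to show that its terms with $\bd\cdot\beta=0$ vanish at $a=0$.

Such a term comes from those $\lambda$ whose support $S$ has $d_S=0$. Then $A_\lambda$ is divisible by $e_S^-$, which equals $\pm e_S^+$ at $a=0$. Thus $\tau$ is scalar.

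\textbf{Step 2.} Let $\mathsf B^{0+}$ and $\mathsf B^\infty$ be the operators $\sum_{\beta\neq0}z^\beta\ev_{2*}([\,\cdot\,]^\vir\cap\ev_1^*(-))$, defined by two-pointed genus zero stable quasimaps and stable maps respectively. By the divisor equation, $D_i\star=D_i+\partial_i\mathsf B^\infty$, where $\partial_i=\partial/\partial t_i$.

Zhou's wall-crossing theorem \cite[\S1.11]{Zh} says that, modulo constant and linear terms, the genus zero quasimap potential is the Gromov--Witten potential with its argument translated by the polynomial part of $\epsilon I_1-\epsilon$. The equivariant statement follows by applying it to finite-dimensional approximations of the Borel construction. Here the translation is by the scalar $\tau$, so the string equation gives
$$\mathsf B^{0+}=\mathsf B^\infty+\tau .$$

\textbf{Step 3.} We use the usual factorization of $I_f$, cf.~\cite[\S5]{CK}, \cite[\S7]{Ok}. Compactify the space of quasimaps by allowing a chain of rational curves at $\infty$. Then $\ev_\infty$ is proper, so the pushforward of the insertion $f$ is polynomial in $\epsilon$. By localization, this pushforward equals $\Upsilon I_f$, where
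$$\Upsilon=1+\sum_{\beta\neq0}z^\beta\ev_{2*}\frac{[Q^{0+}_{0,2}(X,\beta)]^\vir\cap\ev_1^*(-)}{-\epsilon-\psi_1}=1-\frac{\mathsf B^{0+}}{\epsilon}+O(\epsilon^{-2}).$$
For $f\in\cC$, \eqref{equ degree bound} forces $\Upsilon I_f=f|_X$. So $I_f=\Upsilon^{-1}(f|_X)$.

\textbf{Step 4.} Clearly $(\epsilon\partial_i+D_i)I_f=I_{D_if}$. Let $f\in\cC$. Applying Lemma \ref{lem reduction} to $\Delta f$ and antisymmetrizing, we get $I_{D_if}=I_{f'}$. Here $f'$ is a combination of elements of $\cC$ with rational coefficients that do not involve $\epsilon$.

Their poles are as stated. Indeed, if $S$ has dimension vector $\alpha$, then $n_S+\sum_i\alpha_i(\bv_i-1)\equiv\eta_\alpha$ modulo $2$. Taking the coefficient of $\epsilon^0$, and using Steps 2 and 3, we find
$$f'|_X=D_i\star f+(\partial_i\tau)f .$$
For $f=1$, this shows that $\partial_i\tau$ is rational. The rationality of $D_i\star$ follows.

Finally, the operator $\mathsf L=e^{(t\cdot D-\tau)/\epsilon}\,\Upsilon^{-1}$ satisfies $\epsilon\partial_i\mathsf L=\mathsf L\circ(D_i\star)$. So its adjoint at $\epsilon=-1$ is the fundamental solution of $\nabla$ of the form $(1+O(z))e^{-t\cdot D}$. This is \eqref{equ pairing with I}.
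\end{proof}

By homogeneity, the restriction of $\tau$ to the line $t=\bd\log\zeta+2\pi i\delta$ has the form
\begin{equation}\label{equ on u0}
\tau=\mathrm{const}+u_0\,\zeta .
\end{equation}
This defines the constant $u_0$ of the introduction.

\section{Mellin--Barnes integrals}\label{sect on MB}

In this section, we write the flat sections as integrals. Throughout \S\ref{sect on MB} and \S\ref{sect on growth}, all $a_e$ are small positive real numbers.

\subsection{Contours}

Fix a large $K$ and put $\Omega=\{\omega\in\C\mid\Re\omega\geqslant-K|\Im\omega|\}$. We write $\lesssim$ for an inequality up to a factor $C(1+|\omega|)^N$. Stirling's formula and the reflection formula give the following.

\begin{Lemma}\label{lem gamma}
Let $a,a'>0$. The functions below are holomorphic near the indicated sets, and
\begin{enumerate}
\item $|\Gamma(\omega+a)|\lesssim\exp\Re(\omega\log\omega-\omega)$ on $\Omega$,
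\item $|\Gamma(\omega+a)\,\Gamma(a'-\omega)\sin\pi(a'-\omega)|\lesssim1$ on $\Omega$,
\item $|\Gamma(\omega+a)\,\Gamma(a'-\omega)|\lesssim e^{-\pi|\Im\omega|}$ on $\Omega\cap(-\Omega)$.
\end{enumerate}
\end{Lemma}

By a \textit{contour} we mean a curve $\Re x=c(\Im x)$, oriented upwards, where $c$ is $K$-Lipschitz and $c(0)\geqslant0$. It lies in $\Omega$. If $x,x'$ lie on contours with $c\geqslant c'$, then $x-x'\in\Omega$. For $\frac\pi2\leqslant\theta<\pi$, let $\gamma_\theta$ be the contour formed by the two rays $\arg x=\pm\theta$.

\subsection{The integral representation}

Let $\mathcal U=\{\bt\in\C^I\mid\Re t_p<0\text{ if }d_p=0\}$. For $g\in\cP$ and $\bt\in\mathcal U$, define
$$Z_g(\bt)=\frac1{(2\pi i)^{|I|}}\int_{\gamma_\theta^I}g(x)\,e^{-\bt\cdot x}\prod_w\Gamma(w)\,dx .$$
By Lemma \ref{lem gamma}, the integral converges for $\theta$ close enough to $\pi$: the decay is superexponential in the variables with $d_p>0$, and exponential in the others. It does not depend on such $\theta$, and is holomorphic on $\mathcal U$. The same formula defines $Z_g$ for any polynomial $g$. We also define
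$$J_g(\bt)=\int_{X^\ab}e^{-\bt\cdot x}\,I_g^\ab(e^{\bt},-1)\prod_w\Gamma(1+w).$$
By localization, $\int_{X^\ab}$ is a finite combination of derivatives of the integrand at points $x=O(|a|)$. The factorials contributed to $A_\lambda$ by opposite weights cancel, so $|A_\lambda|\leqslant C^{|\lambda|}$ for small $x$. Hence $J_g$ converges for $\Re\bt\ll0$.

\begin{Proposition}\label{prop MB}
For $g\in\cP$ and $\Re\bt\ll0$, we have $Z_g(\bt)=J_g(\bt)$.
\end{Proposition}

\begin{proof}
\textbf{Step 1.} Both families satisfy $\partial F_g/\partial t_p=-F_{x_pg}$, as well as \eqref{equ relation} with $z=e^\bt$. For $J$, this was shown in \S\ref{sect on connection}.

For $Z$, put $\Phi=e^{-\bt\cdot x}\prod_w\Gamma(w)$. Then $z^S(e_S^-\Phi)(x+1_S)=(e_S^+\Phi)(x)$. When we translate $\gamma_\theta^I$ by $[0,1]\cdot1_S$, the function $e_S^-\Phi$ meets no pole. Indeed, each of its Gamma factors has an argument that is either non-real or at least $a_e$. This gives \eqref{equ relation}.

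By Lemma \ref{lem reduction}, both $(Z_g)_{g\in\cP}$ and $(J_g)_{g\in\cP}$ solve the same linear system. Along a real ray $\bt=\bt^0-y(1,\dots,1)$, it has the form $dF/dy=(M+O(e^{-y}))F$. The matrix $M$ is nilpotent at $a=0$, because it raises degrees. So for small $a$, a solution which is $O(e^{-y/4})$ vanishes. As both sides are holomorphic, it suffices to prove this estimate for $Z_g-J_g$ along such rays.

\textbf{Step 2.} For real negative $\bt$, Lemma \ref{lem gamma} and the connectedness of $\cG$ allow us to rotate the contour to $\theta=\frac\pi2$. Write
$$g\prod_w\Gamma(w)=\frac{G(x)}{\prod_ww},\qquad G=g\prod_w\Gamma(1+w).$$
The function $G$ is holomorphic and rapidly decreasing on the tube $|\Re x_p|\leqslant\frac13$. Therefore
$$\widehat G(\eta)=\frac1{(2\pi i)^{|I|}}\int_{i\bR^I}e^{\eta\cdot x}G(x)\,dx=O\big(e^{-\|\eta\|_1/3}\big),\qquad\eta\in\bR^I .$$
On the other hand, $1/\prod_ww=\int_{\bR^I}e^{-\xi\cdot x}\,\mathsf D(\xi)\,d\xi$. Here $\mathsf D(\xi)$ is the integral of $\exp(-\sum_w(w-\bar w)h_w)$ over the polyhedron $\{h_w\geqslant0,\ \sum_wh_w\bar w=\xi\}$, and it is a bounded function. So
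$$Z_g(\bt)=\int_{\bR^I}\mathsf D(\xi)\,\widehat G(-\bt-\xi)\,d\xi .$$

For $\xi$ in the positive orthant, the polyhedron is a moment polyhedron of $X^\ab$. By the Duistermaat--Heckman formula \cite{PW}, $\mathsf D(\xi)$ agrees there with $\mathsf D_+(\xi)=\int_{X^\ab}e^{\xi\cdot x}$. This is an exponential polynomial in $\xi$ with exponents $O(|a|)$. The point $-\bt$ is at distance $y+O(1)$ from the complement of the orthant. So replacing $\mathsf D$ by $\mathsf D_+$ changes the integral by $O(e^{-y/4})$. By Laplace inversion,
$$Z_g(\bt)=\int_{X^\ab}e^{-\bt\cdot x}\,G(x)+O(e^{-y/4}).$$
The first term is the $\lambda=0$ term of $J_g$, and the remaining terms of $J_g$ sum to $O(e^{-y/4})$.
\end{proof}

\begin{Theorem}\label{thm integral}
Let $f\in\cC$, and let $E$ be pulled back from an equivariant object on $\fM_\bv$. For $t\in\C^{Q_0}\cap\mathcal U$ and $\theta$ close to $\pi$,
$$(f,\Psi(E))=\mathrm{const}\cdot e^\tau\int_{\gamma_\theta^I}\Delta f\cdot e^{-(t-2\pi i\delta)\cdot x}\,[E]\,\prod_w\Gamma(w)\,dx .$$
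\end{Theorem}

\begin{proof}
We apply \eqref{equ martin} and \eqref{equ abelianization} to \eqref{equ pairing with I}. By the reflection formula and the Weyl denominator formula,
$$\Delta\,\widehat\Gamma_X=\mathrm{const}\cdot\prod_w\Gamma(1+w)\sum_{\sigma\in W}\sgn(\sigma)\,e^{2\pi i\sigma\rho\cdot x}.$$
Write $e^{2\pi i\delta\cdot x}[E]=\sum_\mu c_\mu e^{2\pi i\mu\cdot x}$, a finite sum over $\mu\in\rho+\bZ^I$. We have $e^{-2\pi i\mu_p}=(-1)^{\bv_i-1}$ for $p$ over $i$. So the right hand side of \eqref{equ pairing with I} is a constant times $e^\tau\sum_\mu c_\mu J_{\Delta f}(t-2\pi i\mu)$. Now use Proposition \ref{prop MB} and analytic continuation.
\end{proof}

\section{Growth of flat sections}\label{sect on growth}

In this section, we prove the estimate on which the main theorems rest.

\begin{Theorem}\label{thm growth}
Assume that $\pm\frac14$ and $\frac12$ are not slopes. Let $E=V_{\nu^1}*\cdots*V_{\nu^l}$ be a basic object of $\pi$. There are constants $C,N$ such that
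$$\|\Psi(E)\|\leqslant C\,r^Ne^{-r\Re u_\pi}\qquad\text{for }\zeta=r\geqslant1 .$$
\end{Theorem}

\begin{proof}
It suffices to bound $(f,\Psi(E))$ for $f\in\cC$. We apply Theorem \ref{thm integral} at $t=\bd\log r+2\pi i\delta-b$. Here $b_i=0$ if $\bd_i>0$, and the other $b_i$ are positive and will tend to zero.

The contour is symmetric and $\Delta f$ is antisymmetric. So we may replace $[E]$ by the single term \eqref{equ symbol}. Put $\phi_k=-2\pi s_k$, so that $\xi_k=e^{i\phi_k}$. On the block $S_k$, write $\nu^k=s_k\bd+\psi^k$. Up to a constant, the integrand is the product of $\Delta f\cdot e^{b\cdot x}$ and of the following factors:
\begin{itemize}
\item[(A)] $\Gamma(x_p+a_e)\,(re^{i\phi_k})^{-x_p}$, for each framing arrow into $p\in S_k$;
\item[(B)] $\Gamma(\omega+a_e)\,\Gamma(a_{e'}-\omega)\sin\pi(a_{e'}-\omega)$ with $\omega=x_p-x_{p'}$, for each edge between $p\in S_k$ and $p'\in S_m$, $k<m$;
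\item[(C)] $e^{2\pi i\psi^k\cdot x}\prod\Gamma(\omega+a_e)\,\Gamma(a_{e'}-\omega)$, for each $k$, where the product is over the edges inside $S_k$.
\end{itemize}
Here we have matched the arrows $e\colon p'\to p$ with the arrows $e'\colon p\to p'$.

Suppose that all variables in $S_k$ lie on one contour $c_k$, and that the contours are \textit{nested}: $c_1\geqslant\dots\geqslant c_l$. Then the integrand is holomorphic by Lemma \ref{lem gamma}, and the factors (B) grow at most polynomially.

\textbf{Step 1: the factors (C).} Put $y=\Im x$ and $B_h=\{p\in S_k\mid y_p>h\}$. We have $|\psi^k|=0$. By Lemma \ref{lem gamma}(3), the factor (C) is bounded by a polynomial times
$$\exp\Big(-2\pi\psi^k\cdot y-\pi\sum_{\{p,p'\}\subset S_k}c_{pp'}|y_p-y_{p'}|\Big)=\exp\Big(-2\pi\int_\bR\big(\psi^k_{B_h}+\tfrac12n_{B_h}\big)\,dh\Big),$$
where $n_B$ is computed inside $S_k$. The last integrand is nonnegative. This is exactly the condition that $\nu^k$ lies in $[s_k,s_k]$.

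By \eqref{equ regular}, the integrand is at least some fixed $\varepsilon>0$ whenever $B_h$ or $S_k\setminus B_h$ is a nonempty set $B$ with $d_B=0$. The block $S_k$ contains elements with $d_p>0$. So (C) decays exponentially in the distance from any $y_p$ to the smallest interval containing $\{y_{p'}\mid p'\in S_k,\ d_{p'}>0\}$.

\textbf{Step 2: the factors (A).} By Lemma \ref{lem gamma}(1), such a factor is bounded by a polynomial times $\exp\big(r\,h_{\phi_k}(x_p/r)\big)$, where
$$h_\phi(\sigma)=\Re(\sigma\log\sigma-\sigma)+\phi\,\Im\sigma .$$
We choose the contour as follows.

If $|\phi|<\frac\pi2$, we take the line $\Re\sigma=\cos\phi$. The derivative of $h_\phi$ along it is $\phi-\arg\sigma$. So the maximum is $h_\phi(e^{i\phi})=-\cos\phi$.

If $|\phi|>\frac\pi2$, we take $\gamma_{|\phi|}$. On it,
$$h_\phi(\sigma)\leqslant\cos\phi\cdot|\sigma|(\log|\sigma|-1)\leqslant-\cos\phi,$$
because $\cos\phi<0$ and $|\sigma|(\log|\sigma|-1)\geqslant-1$.

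In both cases $h_\phi(\sigma)\leqslant-\varepsilon|\Im\sigma|$ for large $\sigma$. This last bound holds uniformly in the whole region between the chosen contour and $\gamma_\theta$, when $\theta$ is close to $\pi$.

\textbf{Step 3: deformation.} In the variable $x=r\sigma$, the chosen contours are
$$c_k(y)=r\cos\phi_k\quad\text{if }|\phi_k|<\tfrac\pi2,\qquad\qquad c_k(y)=|y|\cot|\phi_k|\quad\text{if }|\phi_k|>\tfrac\pi2 .$$
They are nested, because $|\phi_1|\leqslant\dots\leqslant|\phi_l|$. Interpolate linearly between $\gamma_\theta$ and the $c_k$. The intermediate contours are still nested, and $e^{b\cdot x}$ is bounded on them. By Steps 1 and 2, the integrand decays exponentially, uniformly along the deformation. So the integral does not change.

On the final contours we let $b\to0$, by dominated convergence. The left hand side is continuous at $b=0$, by \eqref{equ on delta} and Proposition \ref{prop connection}. Steps 1 and 2 now bound the integrand by a polynomial in $r$ and $x$, times $\exp(-r\sum_k(\bd\cdot\alpha_k)\cos\phi_k)$, times a factor that decays exponentially outside a box of size $O(r)$. Together with \eqref{equ on u0}, this proves the theorem.
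\end{proof}

\section{Stokes structure and the Gamma conjecture II}\label{sect on stokes}

In this section, we show that the bounds of Theorem \ref{thm growth} are sharp, and we deduce Theorems \ref{intro thm exponents} and \ref{intro thm gamma}. The parameter $a$ is again any small complex vector.

\subsection{Recollections on irregular singularities}\label{sect on ode}

Fix a homogeneous basis of $H_\sT^*(X)$. By Proposition \ref{prop connection} and homogeneity, the vector $\mathsf y=\zeta^{\deg/2}\Psi$ satisfies
$$\frac{d\mathsf y}{d\zeta}=\big(-U+\zeta^{-1}B(a,\zeta^{-1})\big)\,\mathsf y .$$
Here $B$ is polynomial, and $U$ is the non-equivariant operator $c_1\star$ at $z=q$. We use the following classical facts \cite{Was,Cop,BJL}.

\begin{enumerate}
\item Let $F_c(a)$ be the space of solutions with $\limsup_{r\to+\infty}r^{-1}\log\|\Psi(r)\|\leqslant-c$. Its dimension is the number of eigenvalues of $U$ with real part at least $c$. It depends holomorphically on $a$.
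\item Over $\C[a][\![\zeta^{-1}]\!]$, the equation splits into blocks indexed by the eigenvalues $u$ of $U$. For each $a$, its solutions have exponential factors $e^{\varphi}$ with $\varphi\in\zeta^{1/k}\C[\zeta^{1/k}]$. Exponential type means that $\varphi=-u\zeta$ throughout the block of $u$.
\item Assume exponential type, and that distinct eigenvalues have distinct real parts. Then the Stokes decomposition $\bigoplus_u\mathsf V_u(a)$ exists and is holomorphic in $a$, and $F_c=\bigoplus_{\Re u\geqslant c}\mathsf V_u$.
\end{enumerate}

\subsection{The Stokes filtration}

\begin{Theorem}\label{thm filtration}
The eigenvalues of $U$ are the $u_\pi$, each counted $b_\pi$ times, and \eqref{equ qde} is of exponential type. If $\pm\frac14$ and $\frac12$ are not slopes, then $F_c(a)$ is spanned by the $\Psi(E)$, where $E$ runs over the basic objects of the configurations with $\Re u_\pi\geqslant c$.
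\end{Theorem}

\begin{proof}
\textbf{Step 1.} Let $a$ be positive. The ray $\arg\zeta=\vartheta$ for $\delta$ is the positive ray for $\delta+\vartheta\bd/2\pi$. This change multiplies $U$, up to conjugation, and all $u_\pi$ by $e^{i\vartheta}$. It preserves the numbers $b_\pi$. So Theorem \ref{thm growth} applies on every ray, apart from finitely many directions modulo $2\pi$. Up to tensoring with line bundles, only finitely many sets of basic objects occur, so the same $a$ serves for all rays.

The basic objects give a basis of solutions by Remark \ref{rmk on equivariant}. By Liouville's formula, its determinant has absolute value $r^{O(1)}|e^{-\zeta\tr U}|$. Comparing with Theorem \ref{thm growth}, we get
$$\Re\Big(e^{i\vartheta}\big(\tr U-\sum_\pi b_\pi u_\pi\big)\Big)\geqslant0$$
for a dense set of $\vartheta$. Hence $\tr U=\sum_\pi b_\pi u_\pi$.

Cramer's rule now shows that, in the inverse of the fundamental matrix, a row belonging to $\pi$ is $O(r^N|e^{u_\pi\zeta}|)$. Therefore any nonzero combination of the basic solutions has norm $r^{O(1)}\max|e^{-u_\pi\zeta}|$, where the maximum is over the configurations that occur in it. This proves the description of $F_c(a)$ for positive $a$.

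By \S\ref{sect on ode}(1), the eigenvalues of $U$ and the numbers $u_\pi$ have the same projections, with multiplicities, in almost every direction. So they coincide.

Moreover, each exponential factor $e^\varphi$ satisfies $\Re(\varphi+u\zeta)=O(\log r)$ on infinitely many rays of a sector, for some $u$. Hence $\varphi=-u\zeta$, and the equation is of exponential type.

\textbf{Step 2.} Positive real vectors form a set of uniqueness for holomorphic functions of $a$. Both $\Psi(E)$ and $F_c(a)$ are holomorphic in $a$. So the description of $F_c(a)$ holds for all small $a$.

Consider a block of rank $m$, twisted by $e^{u\zeta}$, with its standard lattice $\mathcal L$. By the criterion of G\'erard and Levelt \cite{GL}, it is regular singular if and only if $(\nabla_{\zeta\partial_\zeta})^k\mathcal L\subset\zeta^{m-1}\mathcal L$ for all $k$. These are polynomial conditions on $a$. They hold for small positive $a$, hence for all $a$.
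\end{proof}

\subsection{The Euler form}

Let $\iota=(-1)^{\deg/2}\colon H_{-a}\to H_a$, and take $a$ general. Given flat sections $\Psi'$ for the parameter $-a$ and $\Psi$ for the parameter $a$, define
$$\langle\Psi',\Psi\rangle=\big(\iota\Psi'(t+\pi i\bd),\,\Psi(t)\big).$$
By homogeneity and the Frobenius property of $\star$, this nondegenerate pairing does not depend on $t$. On our line, it pairs $\Psi'(e^{\pi i}\zeta)$ with $\Psi(\zeta)$.

We evaluate it as in \cite{Iri1}, by letting $z\to0$. We have $\Gamma(1+w)\Gamma(1-w)\,e^{\pi iw}=2\pi iw/(1-e^{-2\pi iw})$. So the equivariant Riemann--Roch theorem gives
\begin{equation}\label{equ euler}
\langle\Psi(E),\Psi(F)\rangle=\mathrm{const}\cdot\chi_\sT(E,F)\big|_{e^{2\pi ia}},
\end{equation}
with a nonzero constant independent of $E$ and $F$.

\subsection{Proof of the Gamma conjecture II}

Assume that distinct exponents have distinct real parts. A small rotation of $\zeta$ does not change the Stokes decomposition. So we may also assume that $\pm\frac14$ and $\frac12$ are not slopes.

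Let $\cF_u$, resp.\ $\cF_{>u}$, be the subcategory generated by the $\cA_\pi$ with $\Re u_\pi\geqslant\Re u$, resp.\ $\Re u_\pi>\Re u$. Each is generated by a semiorthogonal sequence of admissible subcategories, so it is admissible. Define
$$\cD_u=\{E\in\cF_u\mid\RHom(E,\cF_{>u})=0\}.$$

\begin{Theorem}\label{thm gamma}
The categories $\cD_u$, ordered by decreasing $\Re u$, form a semiorthogonal decomposition of $D^b(X)$. Each $\cD_u$ has a semiorthogonal decomposition whose components are mutations of the $\cA_\pi$ with $u_\pi=u$. For all small $a$, the space $\mathsf V_u(a)$ is spanned by $\Psi(K_\sT(\cD_u))$.
\end{Theorem}

\begin{proof}
By admissibility, $\cF_u=\langle\cF_{>u},\cD_u\rangle$. We obtain this decomposition from that of Theorem \ref{thm sod} by moving the components of $\cF_{>u}$ to the left, and mutating the components they pass. This proves the first two claims. The subcategories $\cF_u$ are generated by equivariant objects, so $K_\sT(X)=\bigoplus_uK_\sT(\cD_u)$ as in Remark \ref{rmk on equivariant}. It therefore suffices to show that $\Psi(K_\sT(\cD_u))\subset\mathsf V_u$.

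Let $a$ be general. For $\Psi'\in\mathsf V_{u'}(-a)$ and $\Psi\in\mathsf V_{u''}(a)$, the constant $\langle\Psi',\Psi\rangle$ is $O(r^Ne^{r\Re(u'-u'')})$ as $r\to+\infty$. So it vanishes if $\Re u'<\Re u''$. By nondegeneracy and a count of dimensions, the annihilator of $\bigoplus_{\Re u''>\Re u}\mathsf V_{u''}(a)$ is $\bigoplus_{\Re u'\leqslant\Re u}\mathsf V_{u'}(-a)$.

Now let $E$ be an equivariant object of $\cD_u$, and consider $\Psi(E)$ for the parameter $-a$. Since $E\in\cF_u$, Theorem \ref{thm filtration} and Remark \ref{rmk on equivariant} give
$$\Psi(E)\in\bigoplus_{\Re u'\geqslant\Re u}\mathsf V_{u'}(-a).$$
By Theorem \ref{thm filtration} again, $\bigoplus_{\Re u''>\Re u}\mathsf V_{u''}(a)$ is spanned by sections $\Psi(F)$ with $F\in\cF_{>u}$. By \eqref{equ euler}, $\Psi(E)$ annihilates them. Hence $\Psi(E)\in\mathsf V_u(-a)$. This holds for general $a$, and so for all small $a$ by continuity.
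\end{proof}

\begin{Remark}\label{rmk on stokes matrix}
The same proof shows that the other orthogonal, $\{E\in\cF_u\mid\RHom(\cF_{>u},E)=0\}$, gives the Stokes summand for the sector $-\pi\leqslant\arg\zeta\leqslant0$. So the Stokes matrix between the two sectors is the matrix of the mutation between the two orthogonals. It is determined by the equivariant Euler form on the basic objects.
\end{Remark}

\begin{Example}
Let $Q$ have one vertex and no arrows, so that $X=\operatorname{Gr}(n,d)$, and let $d>n$. Then $\bS(\alpha,\xi)=0$ for $\alpha>1$, and $u_0=0$. The exponents are $d(\xi_1+\dots+\xi_n)$, where the $\xi_k$ are distinct roots of $\xi^d=(-1)^{n-1}q$. We recover the Gamma conjecture II for Grassmannians \cite{GGI}.
\end{Example}

\section{Example: potentials and Hilbert schemes of points on $\mathbb C^3$}

In this section, we pass to critical cohomology.

\subsection{Quivers with potentials}

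Let $\sw$ be the trace of a potential of $Q$, invariant under a subtorus $\sT_0\subset\sT$. Take $a\in\Lie\sT_0$ small and general. There is a specialization map
$$\mathsf{sp}\colon H^{\sT_0}(X,\sw)\to H^{\sT_0}(X),$$
see \cite[\S7]{COZZ1} and \cite[\S5]{COZZ2}. It commutes with cup products and with quantum multiplication. Its composition with the canonical map from the Borel--Moore homology of $\{\sw=0\}$ is the pushforward to $X$.

So the image $H_\sw\subset H_a$ of $\mathsf{sp}$ is a subconnection of \eqref{equ qde}. Let $\mathsf V^\sw$ be its space of solutions. Let $\cD_u^\sw$ be the category of $\sT_0$-equivariant objects of $\cD_u$ that are supported on $\{\sw=0\}$.

\begin{Proposition}\label{prop potential}
The connection on $H_\sw$ is of exponential type, with Stokes summands $\mathsf V_u\cap\mathsf V^\sw$. For $E\in\cD_u^\sw$, the solution $\Psi(E)$ lies in $\mathsf V_u\cap\mathsf V^\sw$. If the Chern characters of complexes supported on $\{\sw=0\}$ span $H_\sw$, then these solutions span each summand.
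\end{Proposition}

\begin{proof}
A subconnection inherits exponential type, and its Stokes summands are contained in those of the ambient connection. This gives the first claim.

Since $K_{\sT_0}(X)$ is obtained from $K_\sT(X)$ by extension of scalars, Theorem \ref{thm gamma} also applies to $\sT_0$-equivariant objects. If $E$ is supported on $\{\sw=0\}$, then $\Ch(E)$ is pushed forward from there. So $\widehat\Gamma_X\Ch(E)\in H_\sw$, and $\Psi(E)\in\mathsf V^\sw$.

Finally, the projections onto the $\cD_u$ are linear over $\cO(X_0)$. So they preserve the condition on supports, which gives the last claim.
\end{proof}

By base change \cite{Kuz}, the categories $\cD_u$ also induce a semiorthogonal decomposition of the category of matrix factorizations of $\sw$, as in \cite{PT2}.

\subsection{The tripled Jordan quiver}

Let $Q$ have one vertex and three loops $Y_1,Y_2,Y_3$. Take $\sw=\tr Y_1[Y_2,Y_3]$, $\bd=1$ and $\bv=n\geqslant2$. Then $\operatorname{Crit}(\sw)=\Hilb^n(\C^3)$. Let $\sT_0$ be the two-dimensional torus that scales the loops and preserves $\sw$. We take $q=1$, and choose a generic direction for the Stokes sector. Let $p(m)$ be the number of partitions of $m$.

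We need two known facts.
\begin{itemize}
\item The rank of $H^{\sT_0}(X,\sw)$ is the number of plane partitions of $n$, see \cite[\S10.2]{COZZ2}.
\item If $\xi^k=1$, then $\bS(k,\xi)$ contains $p(k/\operatorname{ord}\xi)$ equivariant complexes supported on $\{\sw=0\}$, whose classes in the localized $\sT_0$-equivariant $K$-theory of $\fM_k$ are linearly independent. These are the basis elements of \cite[\S4]{PT1}, pulled back from the commuting stack along the third matrix.
\end{itemize}

\begin{Theorem}\label{thm hilb}
Let $m_n(u)$ be the multiplicity of the exponent $u$ in the quantum differential equation on $H^{\sT_0}(X,\sw)$. Then $\sum_um_n(u)\,e^u$, with $e^u$ a formal exponential, is the coefficient of $y^n$ in
$$\prod_{k\geqslant1}\ \prod_{\xi^k=1}\frac1{1-y^ke^{k\xi}} .$$
The Stokes summand with exponent $u$ is spanned by the $\Psi(E)$ with $E\in\cD_u^\sw$.
\end{Theorem}

\begin{proof}
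Here $\eta_k=2k(n-k)$ is even, so configurations satisfy $\xi_j^{k_j}=1$.

For $\lambda\neq0$, the $\epsilon$-degree of $\Delta(x+\epsilon\lambda)A_\lambda$ is at most $-|\lambda|-2\,\#\{p<p'\mid\lambda_p\neq\lambda_{p'}\}$. This is at most $-2$ when $n\geqslant2$. So $\tau=0$ and $u_0=0$.

For each configuration $\pi$, take the Hall products of the complexes recalled above. They lie in $\cA_\pi$. They are supported on $\{\sw=0\}$, because $\sw$ is additive in short exact sequences. By Theorem \ref{thm sod} and Remark \ref{rmk on equivariant}, their classes in $H_a$ are linearly independent. There are $\prod_jp(k_j/\operatorname{ord}\xi_j)$ of them for each $\pi$. Their total number is the coefficient of $y^n$ in
$$\prod_\xi\ \prod_{m\geqslant1}\big(1-y^{m\operatorname{ord}\xi}\big)^{-1}=\prod_{k\geqslant1}(1-y^k)^{-k},$$
where $\xi$ runs over all roots of unity.

This is the rank of $H^{\sT_0}(X,\sw)$. Hence $\mathsf{sp}$ is injective after localization, and our classes form a basis of $H_\sw$. By Theorem \ref{thm filtration}, each class belonging to $\pi$ contributes one exponent $u_\pi$, which gives the product formula. The last claim follows from Proposition \ref{prop potential}.
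\end{proof}

\begin{Example}
For $\Hilb^2(\C^3)$, the exponents are $2,2,-2$. For $\Hilb^3(\C^3)$, they are $3,\,3,\,3,\,-1,\,3e^{2\pi i/3},\,3e^{-2\pi i/3}$.
\end{Example}

\end{document}
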